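\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Sym}{\operatorname{Sym}}

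\title{Ergodic equilibrium states of ferromagnets on sofic groups\\ are factors of i.i.d.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an infinite, finitely generated sofic group, $A$ a finite set of real spins and $f$ a continuous ferromagnetic potential on $A^\Gamma$. We show that every ergodic equilibrium measure for $f$ is a factor of an i.i.d.\ process. These measures are totally ordered by stochastic domination, are labelled by their magnetization, and are the same for all sofic approximation sequences. There is no assumption on the temperature, on the number of phases or on the modulus of continuity of $f$.

As applications, we show that on an amenable group every ergodic Gibbs measure of a ferromagnetic interaction is Bernoulli and every periodic Gibbs measure is translation-invariant. This extends the Ornstein--Weiss theorem on the plus state to all intermediate phases. We also describe the local limits of ferromagnets on arbitrary sofic approximations.

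\medskip\noindent
\emph{Keywords:} ferromagnets, equilibrium states, factors of i.i.d., Bernoulli shifts, sofic entropy.

\smallskip\noindent
\emph{MSC2020:} 37A35, 37D35, 60K35, 82B20.
\end{abstract}

\section{Introduction}

A classical theorem of Ornstein and Weiss states that the plus state of the Ising model on $\ZZ^d$ is isomorphic to a Bernoulli shift at every temperature. Adams~\cite{Adams} proved it for amenable groups. Later work constructed factor maps from i.i.d.\ processes onto the largest and the smallest Gibbs measure of many monotone systems, on amenable and non-amenable graphs alike~\cite{BergSteif,HJL,HarelSpinka}.

These proofs squeeze the system from the top or from the bottom configuration, so they only reach the two outermost phases. For the Ising model on an amenable Cayley graph there is no other ergodic phase~\cite{Bodineau,Raoufi}, but a general ferromagnet can have many. For instance, take spins in $\{1,\dots,k\}$ on $\ZZ^2$ with energy $\beta(x(g)-x(h))^2$ on each edge. For large $\beta$ and a suitable single-site potential there are $k$ coexisting phases~\cite{PirogovSinai}. The problem is then whether \emph{every} ergodic phase of a ferromagnet is a factor of i.i.d. This is the ferromagnetic case of the old problem of deciding which Markov random fields are Bernoulli~\cite{HollanderSteif}, where in general even the $K$ property does not suffice~\cite{Hoffman}. Outside perturbative regimes and special models, we are not aware of a proof that the intermediate phases are even mixing.

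On a non-amenable group one has to say what a phase is. At low temperature the free Ising state on a regular tree is an ergodic Gibbs measure which is not a factor of i.i.d.; see~\cite{Lyons,NSZ}. However, it is not what one sees on large finite graphs~\cite{MMS}, and it does not maximize the pressure~\cite{Shriver}. We therefore work with equilibrium measures in the sense of sofic entropy theory~\cite{Bowen,Chung}. For amenable groups these are the usual equilibrium measures.

In this paper we solve the problem for all finitely generated sofic groups. We call a continuous potential \emph{ferromagnetic} if it is attractive, and remains so after subtracting some positive multiple of the Ising coupling on a Cayley graph of $\Gamma$ (Definition~\ref{def:ferro}). Many-body terms, infinite range and arbitrary single-site terms are allowed.

\begin{maintheorem}\label{thm:A}
Let $\Gamma$ be an infinite, finitely generated sofic group and $f$ a ferromagnetic potential on $A^\Gamma$. There are a nonempty compact set $M\subset\RR$, an i.i.d.\ process $B$ indexed by $\Gamma$, and measurable equivariant maps $(\varphi_\alpha)_{\alpha\in M}$ with values in $A^\Gamma$, such that the laws $\mu_\alpha$ of $\varphi_\alpha(B)$ have the following properties.
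\begin{enumerate}
\item For every sofic approximation sequence $\Sigma$, the ergodic equilibrium measures for $f$ with respect to $\Sigma$ are exactly the $\mu_\alpha$, and every equilibrium measure is a mixture of them. The sofic entropy of $\mu_\alpha$ does not depend on $\Sigma$.
\item The mean spin under $\mu_\alpha$ is $\alpha$, and $\varphi_\alpha(B)\le\varphi_{\alpha'}(B)$ almost surely whenever $\alpha\le\alpha'$.
\end{enumerate}
\end{maintheorem}

Some order hypothesis is needed, because every ergodic measure on $A^{\ZZ^d}$ is an equilibrium measure for some continuous potential~\cite{IsraelPhelps}. Attractiveness alone is not enough either (Example~\ref{ex:reducible}). For amenable groups the theorem takes the following form.

\begin{maintheorem}\label{thm:B}
Let $\Gamma$ be an infinite, finitely generated amenable group and $\Phi$ an absolutely summable, translation-invariant, ferromagnetic interaction on $A^\Gamma$.
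\begin{enumerate}
\item Every ergodic invariant Gibbs measure for $\Phi$ is isomorphic to a Bernoulli shift, and any two such measures are stochastically comparable.
\item A Gibbs measure which is invariant under a subgroup of finite index is invariant under $\Gamma$.
\item If $\Gamma=\ZZ^d$ and $\Phi$ has finite range, then every ergodic invariant Gibbs measure is extremal among all Gibbs measures.
\end{enumerate}
\end{maintheorem}

A second application concerns finite graphs. For all but countably many values of the external field, the Gibbs distributions on any sofic approximation converge locally to one and the same factor of i.i.d.\ (Theorem~\ref{thm:local}). Local limits of the Ising model on locally tree-like regular graphs were found in~\cite{MMS}. See~\cite{MontanariRen} for recent work on the related question of which free energies are determined by local statistics.

Let us describe the proof and the origin of its ingredients. We write entropy as the energy of a drift added to Brownian motion, following F\"ollmer~\cite{Follmer}, Bou\'e and Dupuis~\cite{BoueDupuis} and Lehec~\cite{Lehec}. This turns the variational principle into a control problem on the group itself, in which a drift may use randomness other than the Brownian motions. The maximum and the minimum of two optimal drifts are optimal. This is the lattice principle of Topkis~\cite{Topkis}; related uses in stochastic control appear in~\cite{CEM,DFFN}. We deduce that optimal drifts are ordered according to their initial velocities. Auxiliary Gaussian variables on the edges then give a non-crossing property, similar to that of minimizers in Aubry--Mather theory~\cite{Moser}. It implies that the only extra randomness in an optimal drift is a single invariant number, the magnetization. Once that number is fixed, the argument of Yamada and Watanabe~\cite{YW} shows that the drift is a function of the Brownian motions. Stochastic differential equations were used to build factors of i.i.d.\ by Nam, Sly and Zhang~\cite{NSZ}, by a different method and in a restricted range of temperatures.

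\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains the definitions and the two facts about Brownian motion that we use. In Section~\ref{sec:control} we set up the control problem and compare it with sofic entropy; the order structure plays no role there. Optimal controls are classified in Section~\ref{sec:proof}, which ends with the proof of Theorem~\ref{thm:A}. The central step is Lemma~\ref{lem:noncrossing}. Section~\ref{sec:applications} contains the applications, and Section~\ref{sec:beyond} discusses potentials that are only attractive.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ferromagnetic potentials}
Throughout, $\Gamma$ is an infinite, finitely generated sofic group with identity $e$, and $A\subset\RR$ is finite. For any set $E$, the group acts on $E^\Gamma$ by $(gx)(h)=x(g^{-1}h)$. We write $\vee$ and $\wedge$ for the coordinatewise maximum and minimum. A \emph{factor of i.i.d.} is the image of a product measure $\lambda^\Gamma$ under a measurable equivariant map. Such a measure is mixing. A \emph{potential} is a continuous function $f\colon A^\Gamma\to\RR$.

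\begin{definition}\label{def:ferro}
A potential $f$ is \emph{attractive} if
\[
\EE f(x\vee x')+\EE f(x\wedge x')\ge \EE f(x)+\EE f(x')
\]
for every pair $(x,x')$ of random configurations whose joint law is $\Gamma$-invariant. It is \emph{ferromagnetic} if there are a finite generating set $S\subset\Gamma$ and $c>0$ such that
\begin{equation}\label{eq:f0}
f_0(x)=f(x)-c^2\sum_{s\in S}x(e)x(s)
\end{equation}
is attractive.
\end{definition}

Every supermodular function, that is, one with $f(x\vee x')+f(x\wedge x')\ge f(x)+f(x')$ for all $x,x'$, is attractive. Hence
\[
f(x)=U(x(e))+\sum_{g\in\Gamma}J_g\,x(e)x(g)
\]
is ferromagnetic for any $U\colon A\to\RR$ and any summable $J_g\ge0$ whose support generates $\Gamma$. It stays ferromagnetic when any continuous supermodular function is added.

\subsection{Sofic entropy and equilibrium measures}
A \emph{sofic approximation sequence} is a sequence $\Sigma$ of maps $\sigma_i\colon\Gamma\to\Sym(V_i)$, with $V_i$ finite and $|V_i|\to\infty$, which has the following property. For all $g,h\in\Gamma$, all but $o(|V_i|)$ points $v\in V_i$ satisfy $\sigma_i(gh)v=\sigma_i(g)\sigma_i(h)v$, and also $\sigma_i(g)v\neq\sigma_i(h)v$ if $g\ne h$. We may and do assume that $\sigma_i(e)$ is the identity.

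We use the description of sofic entropy in~\cite{Austin}. For $w\in E^{V_i}$ and $v\in V_i$ define $\Pi_vw\in E^\Gamma$ by $(\Pi_vw)(g)=w(\sigma_i(g^{-1})v)$. The \emph{empirical measure} of $w$ is $L_w=|V_i|^{-1}\sum_v\delta_{\Pi_vw}$. For $\mu\in\Prob(A^\Gamma)$ let
\[
h_\Sigma(\mu)=\inf_{O\ni\mu}\ \limsup_{i\to\infty}\frac1{|V_i|}\log\bigl|\{w\in A^{V_i}:L_w\in O\}\bigr|,
\]
where $O$ ranges over the weak-$*$ open neighbourhoods of $\mu$. The function $h_\Sigma$ is upper semi-continuous by construction, and equals $-\infty$ at non-invariant measures. The \emph{pressure} of $f$ is
\[
P_\Sigma(f)=\max_\mu\Bigl(h_\Sigma(\mu)+\int f\dd\mu\Bigr),
\]
and the maximizers are the \emph{equilibrium measures} for $f$ with respect to $\Sigma$.

\subsection{Relative entropy and Brownian motion}
Let $\gamma$ denote the standard Gaussian measure on any $\RR^N$, and $D(\cdot\,\|\,\cdot)$ relative entropy. The \emph{energy} of a continuous path $y\colon[0,1]\to\RR^N$ with $y_0=0$ is $\cE(y)=\frac12\int_0^1|\dot y_t|^2\dd t$ if $y$ is absolutely continuous, and $+\infty$ otherwise. The sublevel sets of $\cE$ are compact in the uniform topology.

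\begin{theorem}[F\"ollmer~\cite{Follmer}; see Lehec~\cite{Lehec}]\label{thm:follmer}
Consider pairs $(B,Y)$ on a filtered probability space, where $B$ is a standard Brownian motion in $\RR^N$ with respect to the filtration, and $Y$ is adapted with $\EE\,\cE(Y)<\infty$.
\begin{enumerate}
\item For every such pair, the law $\nu$ of $B_1+Y_1$ satisfies $D(\nu\|\gamma)\le\EE\,\cE(Y)$.
\item Every $\nu$ with $D(\nu\|\gamma)<\infty$ is the law of $B_1+Y_1$ for a pair with $D(\nu\|\gamma)=\EE\,\cE(Y)$.
\end{enumerate}
\end{theorem}

\section{A control problem on the group}\label{sec:control}

From now on we fix a ferromagnetic potential $f$, with $S$ and $c$ as in Definition~\ref{def:ferro}.

\subsection{Gaussian variables on sites and edges}
Let $I=\{o\}\sqcup S$, where $o$ is a new symbol. Let $q\colon\RR\to A$ be a nondecreasing map which sends $\gamma$ to the uniform measure. Its fibres are intervals. The \emph{spin configuration} of $z\in(\RR^I)^\Gamma$ is the element $x\in A^\Gamma$ given by $x(g)=q(z^o(g))$. Put $\ell_s(x)=x(e)+x(s)$ and
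\begin{equation}\label{eq:F}
R(z)=\sum_{s\in S}\Bigl(c\,z^s(e)\,\ell_s(x)-\frac{c^2}{2}\ell_s(x)^2\Bigr),\qquad F(z)=f(x)+R(z).
\end{equation}
There is a constant $C$ such that $|F(z)|\le C(1+|z(e)|)$.

Let $V=V_i$ and let $p$ be a probability vector on $A^V$. Its \emph{lift} $\widehat p$ is the law of the following random element $z\in(\RR^I)^V$. Sample $w$ from $p$. Given $w$, let the coordinates of $z$ be independent, with $z^o(v)$ a standard Gaussian conditioned to lie in $q^{-1}(w(v))$, and $z^s(v)$ a Gaussian of mean $c\,\ell_s(\Pi_vw)$ and variance one. Then
\begin{equation}\label{eq:density}
\log\frac{\mathrm d\widehat p}{\mathrm d\gamma}(z)=|V|\log|A|+\log p(q\circ z^o)+\sum_{v\in V}R(\Pi_vz).
\end{equation}

\subsection{Controls}
Let $\cW$ be the space of continuous paths $[0,1]\to\RR^I$ starting at $0$, and let $\WW$ be the product of Wiener measures on $\cW^\Gamma$. For $Y\in\cW^\Gamma$, we write $Y_t^j(g)$ for the coordinate $j\in I$ at site $g$ and time $t$.

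\begin{definition}
A \emph{filtered system} consists of:
\begin{itemize}
\item a probability space with a measure-preserving action of $\Gamma$;
\item an increasing family $(\cG_t)_{t\in[0,1]}$ of complete $\Gamma$-invariant $\sigma$-algebras with $\cG_0=\bigcap_{t>0}\cG_t$;
\item an equivariant adapted process $B$ with law $\WW$, whose increments after time $t$ are independent of $\cG_t$ for each $t$.
\end{itemize}
A \emph{drift} on it is an equivariant adapted random element $Y$ of $\cW^\Gamma$ with $\EE\,\cE(Y(e))<\infty$. The law of $(B,Y)$ is called a \emph{control}. Its \emph{endpoint} is $Z=B_1+Y_1$, its \emph{spin law} is the law of the spin configuration $x$ of $Z$, and its \emph{value} is
\[
J(Y)=\EE F(Z)-\EE\,\cE(Y(e)).
\]
The control is \emph{strong} if $Y$ is almost surely a measurable function of $B$.
\end{definition}

An invariant probability measure $Q$ on $\cW^\Gamma\times\cW^\Gamma$ with finite mean energy is a control if and only if
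\begin{equation}\label{eq:compat}
\EE_Q[\phi\,\psi]=\EE_Q[\phi]\;\EE_\WW[\psi]
\end{equation}
for all $t\in[0,1)$ and all bounded continuous $\phi,\psi$ depending on finitely many sites, where $\phi$ is a function of $(B,Y)|_{[0,t]}$ and $\psi$ is a function of the increments of $B$ after $t$. Indeed, given~\eqref{eq:compat}, let $\cF_t$ be the completed $\sigma$-algebra generated by $(B,Y)|_{[0,t]}$ for $t>0$, and let $\cF_0=\bigcap_{t>0}\cF_t$. Continuity of paths shows that $\cF_0$ is independent of $B$. We call $(\cF_t)$ the \emph{canonical filtration}. Note that $\cF_0$ need not be trivial. By~\eqref{eq:compat} the controls form a convex set, and $J$ is affine on it.

\begin{lemma}\label{lem:continuity}
Let $Q_n$ be probability measures on $\cW^\Gamma\times\cW^\Gamma$ which converge weakly to a control $Q$, and suppose that $\sup_n\EE_{Q_n}|Z(e)|^2<\infty$. Then the laws of $x$ converge, $\EE_{Q_n}F(Z)\to\EE_QF(Z)$, and $\liminf_n\EE_{Q_n}\cE(Y(e))\ge\EE_Q\cE(Y(e))$.
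\end{lemma}

\begin{proof}
By Theorem~\ref{thm:follmer}(1), each $Z^o(g)$ has an absolutely continuous law under $Q$, so it almost surely avoids the jumps of $q$. Thus $x$ and $F(Z)$ are continuous at $Q$-almost every point. The moment bound makes $F(Z)$ uniformly integrable. The last claim follows from lower semi-continuity of $\cE$.
\end{proof}

\begin{proposition}\label{prop:existence}
The supremum $J^*$ of the values of all controls is finite and attained. The set $\cK$ of optimal controls is convex and weakly compact.
\end{proposition}

\begin{proof}
If a control has mean energy $u$, then $\EE|Y_1(e)|^2\le 2u$, so its value is at most $C'(1+\sqrt u)-u$ for a constant $C'$. Hence $J^*<\infty$, and the mean energy is bounded on each superlevel set of $J$. Such a set is tight, since each of its one-site marginals is. Invariance, condition~\eqref{eq:compat} and the energy bound pass to weak limits, and $J$ is upper semi-continuous on the set by Lemma~\ref{lem:continuity}. Therefore the superlevel sets of $J$ are compact, and the claims follow.
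\end{proof}

\subsection{Controls and sofic entropy}
The next two propositions compare values of controls with sofic entropy. The second applies only to strong controls.

\begin{proposition}\label{prop:upper}
If $h_\Sigma(\mu)>-\infty$, then there is a control with spin law $\mu$ and value at least $h_\Sigma(\mu)+\int f\dd\mu-\log|A|$.
\end{proposition}

\begin{proof}
Write $h=h_\Sigma(\mu)$. Along a subsequence, which we index by $n$, there are nonempty sets $\Omega_n\subset A^{V_n}$ such that $L_w\to\mu$ uniformly over $w\in\Omega_n$ and $\liminf_n|V_n|^{-1}\log|\Omega_n|\ge h$. Let $p_n$ be uniform on $\Omega_n$. Apply Theorem~\ref{thm:follmer}(2) to $\widehat p_n$ to obtain processes $(B^n,Y^n)$ in $(\RR^I)^{V_n}$. Let $Q_n$ be the law of $(\Pi_vB^n,\Pi_vY^n)$, where $v\in V_n$ is independent and uniform. By~\eqref{eq:density},
\begin{equation}\label{eq:energy_n}
\EE_{Q_n}\cE(Y(e))=\frac{D(\widehat p_n\|\gamma)}{|V_n|}=\log|A|-\frac{\log|\Omega_n|}{|V_n|}+\EE_{Q_n}R(Z).
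\end{equation}
The right side is bounded, because $\EE_{Q_n}R(Z)=\frac{c^2}2\sum_s\EE_{Q_n}\ell_s(x)^2$. Each $\sigma_n(g)$ is a permutation, so all one-site marginals of $Q_n$ agree. Hence $(Q_n)$ is tight, and we may assume that it converges to some $Q$ with finite mean energy.

Fix $g\in\Gamma$ and a finite set $K\subset\Gamma$. For all but $o(|V_n|)$ points $v$, the maps $g\Pi_v$ and $\Pi_{\sigma_n(g)v}$ agree on the coordinates in $K$. Thus $Q$ is invariant. Also, for all but $o(|V_n|)$ points $v$, the points $\sigma_n(k^{-1})v$, $k\in K$, are distinct. Conditionally on such a $v$, identity~\eqref{eq:compat} holds exactly for functions of the sites in $K$. Thus $Q$ is a control.

By Lemma~\ref{lem:continuity} the spin law of $Q$ is $\mu$. By the same lemma and~\eqref{eq:energy_n}, its value is at least
\[
\limsup_n\Bigl(\EE_{Q_n}f(x)-\log|A|+\frac{\log|\Omega_n|}{|V_n|}\Bigr)\ge\int f\dd\mu-\log|A|+h.\qedhere
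\]
\end{proof}

\begin{proposition}\label{prop:lower}
If a strong control has spin law $\mu$ and value $J$, then $h_\Sigma(\mu)+\int f\dd\mu-\log|A|\ge J$ for every $\Sigma$.
\end{proposition}

\begin{proof}
The conditional law of $Y|_{[0,t]}$ given $B$ depends only on $B|_{[0,t]}$, and it is a point mass. So $Y$ is adapted to the completed filtration of $B$. We can therefore approximate $\dot Y(e)$ in $L^2(\mathrm dt\otimes\WW)$ by processes
\[
u_t(B)=\sum_{j=1}^{N}\phi_j(B)\,\mathbf 1_{(t_{j-1},t_j]}(t),
\]
where each $\phi_j$ is a bounded measurable function of finitely many paths $B(g)|_{[0,t_{j-1}]}$. The drifts $g\mapsto\int_0^{\cdot}u_t(g^{-1}B)\dd t$ then converge to $Y$ in probability, and their mean energies converge. By Lemma~\ref{lem:continuity}, their spin laws and values converge too. Since $h_\Sigma$ is upper semi-continuous, we may assume that $Y$ itself has this form.

Let $V=V_i$, and let $\widetilde B(v)$, $v\in V$, be independent standard Brownian motions in $\RR^I$. Put
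\[
\widetilde Y(v)=\int_0^{\cdot}u_t(\Pi_v\widetilde B)\dd t,\qquad\widetilde Z=\widetilde B_1+\widetilde Y_1,\qquad w=q\circ\widetilde Z^o.
\]
On any fixed finite set of sites, $(\Pi_v\widetilde B,\Pi_v\widetilde Y)$ has the law of $(B,Y)$ for all but $o(|V|)$ points $v$. Let $\nu$ be the law of $\widetilde Z$, let $p$ be the law of $w$, and let $H(p)$ be its Shannon entropy. Theorem~\ref{thm:follmer}(1), the inequality $D(\nu\|\widehat p)\ge0$ and~\eqref{eq:density} give
\[
\sum_v\EE\,\cE(\widetilde Y(v))\ge D(\nu\|\gamma)\ge\int\log\frac{\mathrm d\widehat p}{\mathrm d\gamma}\dd\nu=|V|\log|A|-H(p)+\sum_v\EE R(\Pi_v\widetilde Z).
\]
All the expectations in the two sums are uniformly bounded, because $u$ is bounded. Hence
\begin{equation}\label{eq:Hp}
\frac{H(p)}{|V|}\ge\log|A|+J-\int f\dd\mu-o(1).
\end{equation}

Let $\psi$ be a function on $A^\Gamma$ which depends on finitely many sites. Each variable $\psi(\Pi_vw)$ depends on a bounded number of the Brownian motions, and each Brownian motion affects a bounded number of these variables. So $\int\psi\dd L_w$ has variance $O(1/|V|)$, and its mean tends to $\int\psi\dd\mu$. Thus $L_w\to\mu$ in probability. For every neighbourhood $O$ of $\mu$,
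\[
H(p)\le\log2+\log|\{w'\in A^V:L_{w'}\in O\}|+\PP(L_w\notin O)\,|V|\log|A|
\]
once $i$ is large. Together with~\eqref{eq:Hp} this proves the proposition.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to show that the extreme points of $\cK$ are strong and totally ordered. We call a drift \emph{optimal} if its value is $J^*$.

\subsection{The initial velocity of an optimal drift}

\begin{lemma}\label{lem:velocity}
Let $Y$ be an optimal drift on a filtered system, with spin configuration $x$. Put $m=\EE[Y_1\mid\cG_0]$ and $a(g)=\EE[x(g)\mid\cG_0]$.
\begin{enumerate}
\item In every coordinate, $Y_t/t\to m$ in $L^2$ as $t\downarrow0$.
\item For every $s\in S$ we have $m^s(e)=c\,(a(e)+a(s))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j\in I$ and write $y=Y^j(e)$. Let $r\in[0,1)$, let $\xi$ be bounded and $\cG_r$-measurable, and let $b$ be a Lipschitz function on $[0,1]$ which vanishes on $[0,r]$. Adding $\varepsilon\, b\cdot(\xi\circ g^{-1})$ to $Y^j(g)$, for every $g$, gives another drift. Its mean energy differs from that of $Y$ by
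\[
\varepsilon\,\EE\Bigl[\xi\int_0^1\dot b_t\,\dot y_t\dd t\Bigr]+O(\varepsilon^2).
\]

(1) For $r<t<1$, take $b$ affine on $[r,t]$ and on $[t,1]$, with $b_t=1$ and $b_r=b_1=0$. The endpoint does not change, so the term of order $\varepsilon$ vanishes. As $\xi$ is arbitrary, the slopes $(y_t-y_r)/(t-r)$ and $(y_1-y_t)/(1-t)$ have the same conditional expectation given $\cG_r$. Therefore
\[
\EE\Bigl[\frac{y_t-y_r}{t-r}\Bigm|\cG_r\Bigr]=N_r,\qquad\text{where }N_r=\frac{\EE[y_1\mid\cG_r]-y_r}{1-r}.
\]
The map $t\mapsto y_t$ is absolutely continuous with values in $L^2$, so it is differentiable in $L^2$ at almost every $r$. Its derivative at $r$ is $\cG_r$-measurable, being a limit of left difference quotients. Letting $t\downarrow r$ gives $\dot y_r=N_r$ for almost every $r$. By reverse martingale convergence, $N_r\to\EE[y_1\mid\cG_0]$ in $L^2$ as $r\downarrow0$. The averages $y_t/t=t^{-1}\int_0^tN_r\dd r$ have the same limit.

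(2) Take $j=s$, $r=0$ and $b_t=t$. The spins do not change, and by~\eqref{eq:F} the quantity $\EE F(Z)$ increases by $\varepsilon c\,\EE[\xi\,\ell_s(x)]$. Optimality gives $\EE[\xi\,y_1]=c\,\EE[\xi\,\ell_s(x)]$ for all bounded $\cG_0$-measurable $\xi$.
\end{proof}

\subsection{Comparing two optimal controls}
Given two controls, let $(B,Y,Y')$ be their relatively independent joining over $B$. That is, $(B,Y)$ and $(B,Y')$ have the given laws, and $Y,Y'$ are conditionally independent given $B$. The law of this triple is invariant. Let $(\cF_t)$ and $(\cF'_t)$ be the two canonical filtrations. Put $\cG_t=\cF_t\vee\cF'_t$ for $t>0$, and $\cG_0=\bigcap_{t>0}\cG_t$.

\begin{lemma}\label{lem:joining}
The filtration $(\cG_t)$ and the process $B$ form a filtered system. For every integrable function $\phi$ of $(B,Y)$ we have $\EE[\phi\mid\cG_0]=\EE[\phi\mid\cF_0]$, and likewise for $(B,Y')$. The $\sigma$-algebras $\cF_0$ and $\cF_0'$ are independent.
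\end{lemma}

\begin{proof}
Let $t>0$. The conditional law of $Y'|_{[0,t]}$ given $(B,Y)$ equals its conditional law given $B$, which depends only on $B|_{[0,t]}$. So $\cF'_t$ and $(B,Y)$ are conditionally independent given $\cF_t$, and $\EE[\phi\mid\cG_t]=\EE[\phi\mid\cF_t]$. Taking for $\phi$ a function of the increments of $B$ after $t$ shows that these increments are independent of $\cG_t$. Letting $t\downarrow0$ completes the proof of the first two claims. Finally, each of $\cF_0$ and $\cF_0'$ is independent of $B$. For $E\in\cF_0$ and $E'\in\cF_0'$ we get $\PP(E\cap E'\mid B)=\PP(E\mid B)\PP(E'\mid B)=\PP(E)\PP(E')$.
\end{proof}

Below, $Y\vee Y'$ and $Y\wedge Y'$ are taken separately in each coordinate, at each site and at each time.

\begin{lemma}\label{lem:lattice}
If $Y$ and $Y'$ are optimal, then so are $Y\vee Y'$ and $Y\wedge Y'$.
\end{lemma}

\begin{proof}
Both processes are equivariant and adapted. For absolutely continuous real functions $y,y'$, the derivatives of $y\vee y'$ and $y\wedge y'$ are almost everywhere a rearrangement of those of $y$ and $y'$. So the sum of the two energies is unchanged.

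Since $Y$ and $Y'$ are added to the same $B$, the new endpoints are $Z\vee Z'$ and $Z\wedge Z'$. Since $q$ is nondecreasing, their spin configurations are $x\vee x'$ and $x\wedge x'$. By~\eqref{eq:f0} and~\eqref{eq:F},
\[
F(z)=f_0(x)-\frac{c^2}2\sum_{s\in S}\bigl(x(e)^2+x(s)^2\bigr)+c\sum_{s\in S}\bigl(z^s(e)x(e)+z^s(e)x(s)\bigr).
\]
The function $f_0$ is attractive, each term of the first sum depends on one spin, and the product of two real variables is supermodular. Hence
\[
\EE F(Z\vee Z')+\EE F(Z\wedge Z')\ge\EE F(Z)+\EE F(Z').
\]
Thus $J(Y\vee Y')+J(Y\wedge Y')\ge2J^*$, and neither term exceeds $J^*$.
\end{proof}

\begin{lemma}\label{lem:noncrossing}
Let $Y$ and $Y'$ be optimal, with spin configurations $x$ and $x'$. Put $a(g)=\EE[x(g)\mid\cF_0]$ and $a'(g)=\EE[x'(g)\mid\cF'_0]$. The following hold almost surely.
\begin{enumerate}
\item For every $g\in\Gamma$, if $a(g)\le a'(g)$ then $x(g)\le x'(g)$.
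\item For every $s\in S$ we have $\bigl(a(e)-a'(e)\bigr)\bigl(a(s)-a'(s)\bigr)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:joining}, $a$ and $a'$ are also the conditional means given $\cG_0$. Let $m=\EE[Y_1\mid\cG_0]$ and $m'=\EE[Y'_1\mid\cG_0]$. Lemma~\ref{lem:velocity}(1), applied to $Y$ and to $Y'$, shows that $(Y\vee Y')_t/t\to m\vee m'$. By Lemma~\ref{lem:lattice} it also applies to $Y\vee Y'$, and gives
\begin{equation}\label{eq:key}
\EE[Y_1\vee Y'_1\mid\cG_0]=m\vee m'.
\end{equation}

(1) Subtracting $m'$ from~\eqref{eq:key} gives $\EE[(Z-Z')^+\mid\cG_0]=(m-m')^+$. So on the event $\{m^o(g)\le m'^{\,o}(g)\}$, which belongs to $\cG_0$, we have $Z^o(g)\le Z'^{\,o}(g)$ and hence $x(g)\le x'(g)$. By symmetry, $x(g)\ge x'(g)$ on its complement. Treating the two events separately, we obtain
\begin{equation}\label{eq:spins}
\EE[x(g)\vee x'(g)\mid\cG_0]=a(g)\vee a'(g).
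\end{equation}
Equivalently, $\EE[(x(g)-x'(g))^+\mid\cG_0]=(a(g)-a'(g))^+$, which proves (1).

(2) Consider the coordinate $s$ of~\eqref{eq:key} at the site $e$. Apply Lemma~\ref{lem:velocity}(2) to $Y\vee Y'$ on the left, using~\eqref{eq:spins}, and to $Y$ and $Y'$ on the right. After dividing by $c$ we get
\[
\bigl(a(e)\vee a'(e)\bigr)+\bigl(a(s)\vee a'(s)\bigr)=\bigl(a(e)+a(s)\bigr)\vee\bigl(a'(e)+a'(s)\bigr).
\]
With $\delta=a-a'$ this reads $\delta(e)^++\delta(s)^+=(\delta(e)+\delta(s))^+$. That is impossible when $\delta(e)\delta(s)<0$.
\end{proof}

\subsection{Extreme optimal controls}
For a control $Q$ write $\alpha(Q)=\EE_Q\,x(e)$.

\begin{proposition}\label{prop:extreme}
Every extreme point of $\cK$ is strong. If $Q,Q'$ are extreme points with $\alpha(Q)\le\alpha(Q')$, then their spin configurations, viewed as functions of the same $B$, satisfy $x\le x'$ almost surely. If $\alpha(Q)=\alpha(Q')$, then $Q=Q'$.
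\end{proposition}

\begin{proof}
Let $Q\in\cK$. We first show that $a(g)=\EE_Q[x(g)\mid\cF_0]$ does not depend on $g$. Join $Q$ with itself. By Lemma~\ref{lem:joining}, the fields $a$ and $a'$ are independent and have the same invariant law. Fix $s\in S$ and $\theta\in\RR$. Since $a(e)$ and $a(s)$ have the same distribution, the events
\[
\{a(e)>\theta\ge a(s)\}\qquad\text{and}\qquad\{a'(e)\le\theta<a'(s)\}
\]
have the same probability. They are independent, and their intersection is null by Lemma~\ref{lem:noncrossing}(2). So both are null. Letting $\theta$ range over the rationals gives $a(e)=a(s)$ almost surely. By invariance $a(g)=a(gs)$ for all $g$. Since $S$ generates $\Gamma$, all the $a(g)$ equal one random variable $\bar a$, which is $\Gamma$-invariant and $\cF_0$-measurable.

Suppose that $\bar a$ is not almost surely constant. Then some event $E=\{\bar a>\theta\}$ has probability in $(0,1)$. The conditional measures $Q(\cdot\mid E)$ and $Q(\cdot\mid E^c)$ are invariant and have finite mean energy. They satisfy~\eqref{eq:compat}, because $E\in\cF_t$ for every $t$. So they are distinct controls, and both are optimal because $J$ is affine. Thus $Q$ is not extreme. We conclude that $a(g)=\alpha(Q)$ almost surely, for all $g$, whenever $Q$ is extreme.

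Now join two extreme points $Q,Q'$ with $\alpha(Q)\le\alpha(Q')$. Lemma~\ref{lem:noncrossing}(1) gives $x\le x'$. If $\alpha(Q)=\alpha(Q')$, it gives $x=x'$. In that case consider the drift $(Y+Y')/2$. The fibres of $q$ are intervals, so its spin configuration is also $x$. Since $F$ is affine in $z$ when the spins are fixed, the parallelogram law gives
\[
J\Bigl(\frac{Y+Y'}2\Bigr)=J^*+\frac14\,\EE\,\cE\bigl(Y(e)-Y'(e)\bigr).
\]
Hence $Y=Y'$ almost surely, and $Q=Q'$. Finally take $Q'=Q$. Two conditionally independent copies of $Y$ given $B$ then coincide, so the conditional law of $Y$ given $B$ is a point mass. Thus $Q$ is strong.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $M$ be the set of numbers $\alpha(Q)$, where $Q$ ranges over the extreme points of $\cK$. It is nonempty by Proposition~\ref{prop:existence} and the Krein--Milman theorem. By Proposition~\ref{prop:extreme}, each $\alpha\in M$ comes from a unique extreme point, whose spin configuration has the form $\varphi_\alpha(B)$. The map $\varphi_\alpha$ is equivariant because the control is invariant. None of these objects involves a sofic approximation, and the same proposition gives assertion (2).

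Fix $\Sigma$. Propositions~\ref{prop:upper} and~\ref{prop:lower} give, for every $\alpha\in M$,
\begin{equation}\label{eq:pressure}
P_\Sigma(f)\le J^*+\log|A|\le h_\Sigma(\mu_\alpha)+\int f\dd\mu_\alpha\le P_\Sigma(f).
\end{equation}
So each $\mu_\alpha$ is an equilibrium measure, and its entropy does not depend on $\Sigma$. It is ergodic, being a factor of i.i.d.

Conversely, let $\mu$ be an equilibrium measure. By Proposition~\ref{prop:upper} and~\eqref{eq:pressure}, it is the spin law of some $Q\in\cK$. The set $\cK$ is compact, convex and metrizable, so by Choquet's theorem $Q$ is a mixture of extreme points. Therefore $\mu$ is a mixture of the $\mu_\alpha$. If $\mu$ is ergodic, it is one of them. This proves (1).

It remains to see that $M$ is closed. Let $\alpha_n\in M$ converge monotonically to $\alpha$. By (2), $\varphi_{\alpha_n}(B)$ converges almost surely. The law of the limit is a factor of i.i.d.\ with mean spin $\alpha$, and it is an equilibrium measure by upper semi-continuity. By (1), $\alpha\in M$ and this law is $\mu_\alpha$. The argument also shows that $\alpha\mapsto\mu_\alpha$ is continuous.
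\end{proof}

\section{Applications}\label{sec:applications}

We begin with amenable groups. Let $\Phi=(\Phi_K)$ be a translation-invariant interaction on $A^\Gamma$, indexed by the finite subsets $K$ of $\Gamma$, with $\sum_{K\ni e}\|\Phi_K\|_\infty<\infty$. Put $H_\Lambda=\sum_{K\cap\Lambda\ne\varnothing}\Phi_K$. A \emph{Gibbs measure} is a measure whose conditional law in each finite set $\Lambda$, given the outside, is proportional to $\exp H_\Lambda$. We say that $\Phi$ is \emph{ferromagnetic} if the potential $f_\Phi=\sum_{K\ni e}\Phi_K/|K|$ is.

When $\Gamma$ is amenable, the usual lattice condition suffices: $\Phi$ is ferromagnetic if it is the sum of a positive Ising coupling on a Cayley graph and an interaction $\Phi'$ whose Hamiltonians $H'_\Lambda$ are supermodular in the spins of $\Lambda$. Indeed, along a F\o lner sequence, $\sum_{g\in\Lambda}f_{\Phi'}(g^{-1}x)$ differs uniformly by $o(|\Lambda|)$ from $H'_\Lambda$ with a fixed boundary condition. Taking expectations shows that $f_{\Phi'}$ is attractive.

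\begin{proof}[Proof of Theorem~\ref{thm:B}]
For amenable groups, sofic entropy equals Kolmogorov--Sinai entropy~\cite{BowenAmenable,KerrLi}, and every invariant Gibbs measure on the full shift is an equilibrium measure for $f_\Phi$; see~\cite{BGMT}. By Theorem~\ref{thm:A}, every invariant Gibbs measure is a mixture of the $\mu_\alpha$.

(1) An ergodic invariant Gibbs measure is some $\mu_\alpha$, and these are stochastically ordered. The single-site conditional probabilities of a Gibbs measure are bounded away from zero and $\Gamma$ is infinite, so the action is essentially free. An essentially free factor of a Bernoulli shift of an amenable group is isomorphic to a Bernoulli shift~\cite{OW}.

(2) Let $\nu$ be a Gibbs measure invariant under a subgroup $\Gamma_0$ of finite index, which we may take to be normal. The average $\mu$ of the translates of $\nu$ is an invariant Gibbs measure, and $\nu\le[\Gamma:\Gamma_0]\,\mu$. The density $\rho=\mathrm d\nu/\mathrm d\mu$ is $\Gamma_0$-invariant. Each $\mu_\alpha$ is mixing, hence $\Gamma_0$-ergodic. So $\rho$ is almost surely constant on almost every component $\mu_\alpha$ of $\mu$. Thus $\rho$ is $\Gamma$-invariant, and so is $\nu$.

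(3) By (1) the measure is a Markov random field with the $K$ property. Such a field has trivial full tail~\cite{HollanderSteif}, and a tail-trivial Gibbs measure is extremal~\cite[Theorem 7.7]{Georgii}.
\end{proof}

We now return to general sofic groups. The \emph{Gibbs distribution} of $f$ on $A^{V_i}$ gives each $w$ probability proportional to $\exp\sum_{v\in V_i}f(\Pi_vw)$.

\begin{theorem}\label{thm:local}
Let $f$ be ferromagnetic, let $\Sigma$ be a sofic approximation sequence, and let $w_i$ be sampled from the Gibbs distribution of $f$ on $A^{V_i}$.
\begin{enumerate}
\item The distance from $L_{w_i}$ to the set of mixtures of the $\mu_\alpha$ tends to zero in probability.
\item There is a countable set $T\subset\RR$, independent of $\Sigma$, with the following property. If $f$ is replaced by $f+\lambda\,x(e)$ with $\lambda\notin T$, then $L_{w_i}$ converges in probability to a factor of i.i.d.\ which does not depend on $\Sigma$.
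\end{enumerate}
\end{theorem}

\begin{proof}
(1) Write $P=P_\Sigma(f)$. The weight of $w$ is $\exp(|V_i|\int f\dd L_w)$. Equation~\eqref{eq:pressure} holds for every subsequence of $\Sigma$, with the same value of $P$. Counting the $w$ with $L_w$ near one fixed $\mu_\alpha$, we see that the total weight is at least $\exp(|V_i|(P-o(1)))$.

Let $O$ be an open set containing all mixtures of the $\mu_\alpha$. Every $\nu\notin O$ satisfies $h_\Sigma(\nu)+\int f\dd\nu<P$. So $\nu$ has a neighbourhood such that, for some $\eta>0$ and all large $i$, the $w$ with $L_w$ in that neighbourhood have total weight at most $\exp(|V_i|(P-\eta))$. Finitely many such neighbourhoods cover the complement of $O$. Hence $\PP(L_{w_i}\notin O)\to0$.

(2) The potential $f+\lambda\,x(e)$ is ferromagnetic. Its pressure is a convex function of $\lambda$, and by~\eqref{eq:pressure} it does not depend on $\Sigma$. Every element of the corresponding set $M$ is a subgradient of this function at $\lambda$. So $M$ is a single point except at the countably many $\lambda$ where the function is not differentiable. Now apply (1).
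\end{proof}

If $f=f_\Phi$ for an absolutely summable interaction, then the measures $\mu_\alpha$ are Gibbs measures for $\Phi$, by the Lanford--Ruelle theorem for sofic groups~\cite{BM}.

\section{Beyond ferromagnetic potentials}\label{sec:beyond}

The condition $c>0$ was used only in Lemma~\ref{lem:noncrossing}(2). It cannot simply be dropped.

\begin{example}\label{ex:reducible}
Let $\Gamma=\ZZ^2$, $A=\{-1,1\}$ and $f(x)=\beta\,x(0,0)\bigl(x(2,0)+x(0,2)\bigr)$ with $\beta$ large. This potential is attractive, and describes four independent Ising models on the cosets of $2\ZZ^2$. Put the plus state on one coset and the minus state on the other three, and average over translations. The result is an ergodic equilibrium measure which is not mixing.
\end{example}

There are natural attractive models which do not split in this way but are not covered by Definition~\ref{def:ferro}. The main one is the random-cluster model with cluster weight greater than one. There the interaction between two adjacent edges vanishes for some configurations of the other edges, so no Ising coupling can be subtracted. Our proof does not apply to it as it stands.

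\begin{question}
Is every ergodic equilibrium measure of the random-cluster model with cluster weight greater than one, on a Cayley graph of a sofic group, a factor of i.i.d.?
\end{question}

\end{document}
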